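# Ballistic sampling of non-smooth log-concave measures from a cold start

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithms, the dimension-free first-order query complexity of sampling from $e^{-f(x)-\alpha|x|^2/2}$ with $f$ convex and $G$-Lipschitz. It is $\widetilde\Theta(G/\sqrt\alpha)$; the previous upper bound was $\widetilde O(G^2/\alpha)$. The same method samples a standard Gaussian restricted to a convex body containing the unit ball with $\widetilde O(n^2)$ membership queries, and a near-isotropic log-concave density with $\widetilde O(n^{17/8})$ evaluations. No warm start is needed. The previous bound for both tasks was $\widetilde O(n^{5/2})$.

## 1. Introduction

We count expected oracle queries and allow exact real arithmetic. Error means total variation distance (TV), and $0<\varepsilon\le1/4$. The notation $\widetilde O$ hides polylogarithmic factors in the parameters and in $1/\varepsilon$.

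### 1.1 Previous results

**Lipschitz potentials.** Let $\mu_f\propto e^{-f-\alpha|x|^2/2}$ on $\mathbb R^d$, with $f$ convex and $G$-Lipschitz. A first-order query returns $f(x)$ and a subgradient. The bounds for subgradient Langevin methods [1, 2] are polynomial in $1/\varepsilon$. The best dimension-free bound we know is $\widetilde O(G^2/\alpha)$, due to Gopi, Lee and Liu [3]; see also Fan, Yuan and Chen [4]. Recent accelerated samplers such as [5] assume smoothness and have polynomial dependence on $d$.

**Cold starts.** A near-isotropic convex body in $\mathbb R^n$ can be sampled with $\widetilde O(n^2)$ membership queries from a warm start. Without one, Cousins and Vempala [6] obtained $\widetilde O(n^3)$. Kook and Vempala reduced this to $\widetilde O(n^{2.75})$ and then to $\widetilde O(n^{2.5})$ [7]. They write that it is "conceivable that $n^{2.5}$ is the best possible complexity for cold-start sampling".

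Liu, Peng, Stepin and Tang [8] accelerated warm-start sampling with reflected kinetic dynamics. Their initialization costs $\widetilde O(n^{5/2}+n^2R)$, where $R^2=\mathbb E|X|^2$. Vempala [9] proved a nearly quadratic lower bound for general convex bodies.

### 1.2 New results

**Theorem 1.** Put $\bar G=\max(1,G/\sqrt\alpha)$.

(a) In every dimension, $\mu_f$ can be sampled with error $\varepsilon$ using $O(\bar G\log^5(2\bar G/\varepsilon))$ first-order queries.

(b) For large $\bar G$ and sufficiently large dimension, error $1/4$ requires $\Omega(\bar G/\sqrt{\log\bar G})$ first-order queries.

**Theorem 2.** Let $K\subset\mathbb R^n$ be a convex body with $B(0,1)\subset K\subset B(0,D)$, and let $\sigma\ge1$. Then $N(0,\sigma^2I)$ conditioned on $K$ can be sampled with error $\varepsilon$ using $\widetilde O(n^2\sigma)$ membership queries.

**Theorem 3.** Let $X$ have density proportional to $e^{-V}$ on $\mathbb R^n$, with $V$ closed and convex, possibly taking the value $+\infty$. As in [7], assume $B(0,1)\subset\{V\le\inf V+10n\}$. Suppose we are given $1\le\kappa\le R^2\le n\kappa$ with $\mathbb EXX^\top\preceq\kappa I$ and $\mathbb E|X|^2\le R^2$. Then $X$ can be sampled with error $\varepsilon$ using
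$$\widetilde O(n^2R^{1/4}\kappa^{3/8})$$
evaluations of $V$. In near-isotropic position, where $\kappa=O(1)$, this is $\widetilde O(n^{17/8})$.

Thus $n^{5/2}$ is not the cold-start complexity. We do not reach exponent $2$ for all near-isotropic targets. Section 6 reaches it for symmetric bodies, assuming a conjecture of Bizeul. Theorems 1–3 are unconditional.

### 1.3 Method and credit

Frühwirth and Habring [1], building on [2], analyse non-smooth Langevin dynamics by applying the subgradient inequality along an optimal coupling with the target. Convexity then replaces smoothness. We apply this idea to the *second* time derivative of the Wasserstein distance, for a particle that receives subgradient kicks. As in [1], the resulting estimate has a bias and is combined with a separate ergodicity argument.

The use of optimal transport to prove accelerated entropy decay is due to Lu [10]; see [11] for Hamiltonian and piecewise deterministic versions. Our process is related to the Boomerang sampler [12] and the velocity-jump processes of [13]. Its new feature is a small correction to each kick that makes entropy almost monotone from every initial law, at a fixed query rate. We also use the proximal sampler and its contraction analysis [14], finite-difference subgradients [15], and the epigraph lift used in [7].

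### 1.4 Standard facts

We write $\gamma$ for the standard Gaussian, $\mu|_K$ for conditioning, $C_P$ for the Poincaré constant, and $\mathcal E(\rho)=-\int\rho\log\rho$. The letters $C,c$ denote universal constants.

* **(F1)** A $(1/s)$-strongly log-concave $\mu$ satisfies $C_P\le s$, $\operatorname{Ent}_\mu r\le\frac s2\int|\nabla r|^2/r\,d\mu$, Talagrand's inequality $W_2^2(\rho,\mu)\le2s\,\mathrm{KL}(\rho\|\mu)$, and $\log\mathbb Ee^{h-\mathbb Eh}\le s\operatorname{Lip}(h)^2/2$.
* **(F2)** (Prékopa) Marginals of log-concave functions are log-concave.
* **(F3)** (Brenier, McCann [16]) The optimal map $T$ between densities $\rho,\nu$ with finite second moments is the gradient of a convex function. At $\rho$-a.e. $x$ it has a derivative $A(x)\succ0$, and $\rho(x)=\nu(T(x))\det A(x)$.
* **(F4)** (Klartag [17]) A log-concave measure on $\mathbb R^n$, $n\ge2$, has $C_P\le C\|\mathrm{Cov}\|_{\rm op}\log n$.
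* **(F5)** (Borell) If $\mu$ is log-concave, $N$ is a seminorm and $\mu(N\le t)\ge3/4$, then $\mu(N>ut)\le Ce^{-cu}$.

By (F1), if $h$ is Lipschitz and $\mu\propto e^{-h}\gamma$, then
$$\mathrm{KL}(\gamma\|\mu)\le\operatorname{Lip}(h)^2/2.\tag{1}$$

## 2. Sampling a Gaussian behind a soft wall

Fix $\eta=10^{-3}$. Let $K\subset\mathbb R^d$ be closed with $\gamma(K)>0$. Let $\psi\ge0$ be $L$-Lipschitz, with $L\ge1$. An oracle returns a random vector $g(x)$, using fresh randomness at each call. Assume:

* **(W1)** $\psi\le\delta$ on $K$, and $\int e^{-\psi/4}d\gamma\le e^\eta\gamma(K)$.
* **(W2)** $|g|\le L$, and $|\mathbb Eg(x)-\nabla\psi(x)|\le\delta$ for a.e. $x$.
* **(W3)** $\mathbb E\sup_{y\in K}[\psi(x)-g(x)\cdot(x-y)]_+\le\eta+\psi(x)/5$ for all $x$.

Condition (W3) is an approximate subgradient inequality.

**Proposition 4.** Let $\ell=\log(2L/\varepsilon)$ and $\delta=c(\varepsilon/\ell)^2$. There is an algorithm making $O(L\ell^{7/2})$ oracle calls and $O(\ell)$ membership tests in $K$ whose output, under (W1)–(W3), is within $\varepsilon$ of $\gamma|_K$.

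In this section, $\mu\propto e^{-\psi}\gamma$ and $\nu=\gamma|_K$.

### 2.1 The algorithm

Put $w_0=C\sqrt{\log(2L/\delta)}\ge1$ and $\Lambda=10L(w_0+1)$. Let $\chi$ be the odd function whose derivative equals $1$ on $[0,w_0]$, decreases linearly to $0$ on $[w_0,w_0+1]$, and vanishes afterwards.

Let $\varphi$ be the standard normal density. For $0<a\le L/\Lambda$, define probability densities on $\mathbb R$ by
$$p_a(w)=\Theta_a^{-1}e^{a(w-\chi(w))}\varphi(w),\qquad q_a(w)=(1-a\chi(w))\varphi(w).$$
Let $S_a$ be the increasing map that transports $p_a$ to $q_a$.

One **round**, with Markov kernel $P$, starts from $X_0$ and proceeds as follows.

1. Draw $V_0\sim\gamma$, and a time $\tau$ with density $\frac12\sin t$ on $[0,\pi]$.
2. Follow $\dot X=V$, $\dot V=-X$, except at the times of a Poisson process of rate $\Lambda$.
3. At each such time query $g=g(X)$. If $g\ne0$, put $a=|g|/\Lambda$ and replace the component $w=V\cdot g/|g|$ by $S_a(w)$. We call each Poisson event a *kick*.
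4. Return $X_\tau$.

**Lemma 5.** We have $2\Lambda(\Theta_a-1)\le\delta$. Each kick changes $V$ by $-\lambda g/\Lambda$ for some $\lambda\in[3/4,5/4]$.

*Proof.* Since $w-\chi(w)\le0$ for $w\le w_0$, we have $\Theta_a-1\le\int_{w_0}^\infty e^w\varphi\le Ce^{-w_0^2/4}$. This gives the first claim.

Next, $a|\chi|\le1/10$ and $a\le1/20$. For $0\le b\le5a/4$,
$$\frac d{dw}\log\frac{p_a(w+b)}{q_a(w)}=a-b+a[\chi'(w)-\chi'(w+b)]+\frac{a^2\chi(w)\chi'(w)}{1-a\chi(w)}.$$
The last two terms have total size at most $a/16+a/9<a/4$. The ratio therefore increases for $b=3a/4$ and decreases for $b=5a/4$. A monotone likelihood ratio orders quantiles, so $w-5a/4\le S_a(w)\le w-3a/4$. ∎

### 2.2 Entropy is almost monotone

Let $\rho_t$ be the law of $X_t$ and put
$$H(t)=\mathrm{KL}(\mathrm{Law}(X_t,V_t)\|\mu\otimes\gamma)=H_x(t)+H_v(t),$$
where $H_x(t)=\mathrm{KL}(\rho_t\|\mu)$ and $H_v(t)=\mathbb E\,\mathrm{KL}(\mathrm{Law}(V_t|X_t)\|\gamma)$. Assume $H(0)<\infty$.

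Write $Z_t=(X_t,V_t)$. On $[0,\pi]$ we have $|Z_t|\le\Xi:=|Z_0|+\#\{\text{kicks}\}$, and $\mathbb E\Xi^2<\infty$.

**Lemma 6.** $1+H(t)\le e^{2\delta t}(1+H(0))$.

*Proof.* Let $\Gamma=\gamma\otimes\gamma$. It is invariant under the rotation $\Phi_t$ of step 2. Let $z^+$ denote the state $z$ after a kick, and put $k(z)=\Lambda(1-\mathbb E_g[a\chi(w)])$. Terms containing $a$ are zero when $g=0$.

Under $\Gamma$, given $x$ and $g$, the component $w$ is standard normal and independent of the rest of $v$. The definition of $S_a$ and Lemma 5 give, for $F\ge0$,
$$\Lambda\int\mathbb E_g[e^{a(w-\chi(w))}F(z^+)]\,d\Gamma\le\int(k+\delta)F\,d\Gamma.\tag{2}$$
Define
$$N_t=\sum_{\text{kicks}\le t}a(w-\chi(w))+\int_0^t(\Lambda-k(Z_s))\,ds.$$
We claim that
$$\mathbb E_{Z_0\sim\Gamma}[e^{N_t}F(Z_t)]\le e^{\delta t}\int F\,d\Gamma.\tag{3}$$

Restrict the expectation to paths with fewer than $j$ kicks and induct on $j$. The case $j=0$ is trivial. Put $k_s(z)=k(\Phi_{s-t}z)$ and $E_s=\exp(-\int_s^tk_u\,du)$. Decompose according to the time $s$ of the last kick, if there is one. The induction hypothesis and (2) give the bound
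$$\int F\Big[E_0+\int_0^te^{\delta s}(k_s+\delta)E_s\,ds\Big]d\Gamma.$$
The inner integrand is the derivative of $e^{\delta s}E_s$, so the bracket equals $e^{\delta t}$. Letting $j\to\infty$ proves (3).

Put $M_t=N_t+\psi(X_0)-\psi(X_t)$. Applying (3) to $e^{-\psi}F$ gives
$$\mathbb E_{Z_0\sim\mu\otimes\gamma}[e^{M_t}F(Z_t)]\le e^{\delta t}\int F\,d(\mu\otimes\gamma).$$
The actual path law has relative entropy $H(0)$ with respect to the path law started from $\mu\otimes\gamma$. The Donsker–Varadhan formula therefore yields
$$H(t)\le H(0)+\delta t-\mathbb EM_t.$$
In particular $H$ is bounded on $[0,\pi]$, so every $X_s$ has a density and $\psi$ is almost surely differentiable at $X_s$. Since $\Lambda aw=g\cdot V$,
$$\mathbb EM_t=\int_0^t\mathbb E\big[V_s\cdot(\mathbb E_gg(X_s)-\nabla\psi(X_s))\big]ds.$$
The integrand has size at most $\delta\,\mathbb E|\mathbb E[V_s|X_s]|\le\delta\sqrt{2H(s)}\le\delta(1+H(s))$. Grönwall's lemma finishes the proof. ∎

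### 2.3 A second-order transport inequality

Fix $t$ and drop it from the notation. Let $T$ be the optimal map from $\rho$ to $\nu$, and let $Y=T(X)$.

**Lemma 7.** For every $\theta>0$ there are random vectors $Y_h\sim\nu$, defined for small real $h$, such that $\|Y_h-Y\|_\infty=O(|h|)$ and
$$\limsup_{h\to0}\frac1{h^2}\mathbb E\Big[\tfrac12|X+hV-Y_h|^2-\tfrac12|X-Y|^2-hV\cdot(X-Y)\Big]\le H_v+\frac{\mathcal E(\rho)-\mathcal E(\nu)}2+\theta.$$

*Proof.* Let $A=A(X)$ be as in (F3). Conditionally on $X$, couple $A^{1/2}V$ optimally with a standard Gaussian $N$, and set $\zeta=A^{-1/2}N$. Expanding both sides of Talagrand's inequality for this coupling gives
$$\mathbb E[V\cdot A\zeta-\tfrac12\zeta\cdot A\zeta\mid X]\ge J:=\mathcal E(\mathrm{Law}(V|X))+\tfrac12\log\det A-\tfrac d2\log2\pi.\tag{4}$$
By (F3), $\mathbb E\log\det A=\mathcal E(\nu)-\mathcal E(\rho)$. Hence $J$ is integrable and
$$\tfrac12\mathbb E|V|^2-\mathbb EJ=H_v+\tfrac12(\mathcal E(\rho)-\mathcal E(\nu)).\tag{5}$$

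Let $U_B$ be the set of differentiability points $x$ of $T$ such that $|T(x')-T(x)|\le B|x'-x|$ whenever $T(x')$ is defined and $|x'-x|\le1/B$. These sets increase to a set of full $\rho$-measure. Let $\Omega=\{X\in U_B,\ |\zeta|\le B'\}$, and let $m(x,\zeta)$ be the density of $(X,\zeta)$ multiplied by the indicator of $\Omega$. It is even in $\zeta$.

On $\Omega$, set $X'=X+h\zeta$ with probability $\min\{1,m(X+h\zeta,\zeta)/m(X,\zeta)\}$. In all other cases set $X'=X$. Accepted moves have density $\min\{m(x,\zeta),m(x+h\zeta,\zeta)\}$, which is invariant under $(x,\zeta)\mapsto(x+h\zeta,-\zeta)$. So $(X,X')$ is exchangeable. The probability of a rejection on $\Omega$ tends to $0$ with $h$, by continuity of translations in $L^1$.

Put $Y_h=T(X')$. Then $Y_h\sim\nu$, and $|Y_h-Y|\le BB'|h|$ for small $h$. By exchangeability, the expectation in the lemma equals
$$\tfrac{h^2}2\mathbb E|V|^2-\mathbb E\big[(hV-\tfrac12(X'-X))\cdot(T(X')-T(X))\big].$$
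After division by $h^2$, dominated convergence gives the limit
$$\tfrac12\mathbb E|V|^2-\mathbb E[1_\Omega(V\cdot A\zeta-\tfrac12\zeta\cdot A\zeta)].$$
For fixed $B$, the last integrand is dominated by $\sqrt B|V||N|+|N|^2$. By (4), its expectation tends, as $B'\to\infty$, to a limit that is at least $\mathbb E[1_{X\in U_B}J]$. Choose $B$ and then $B'$ large, and use (5). ∎

Put $u(t)=\frac12W_2^2(\rho_t,\nu)$ and $D_hu(t)=h^{-2}(u(t+h)+u(t-h)-2u(t))$.

**Lemma 8.** The quotients $D_hu(t)$ are bounded above uniformly for $0<h\le t\le\pi-h$, and
$$\limsup_{h\downarrow0}D_hu(t)+u(t)\le2H_v(t)-\tfrac13H_x(t)+\tfrac94\eta.$$

*Proof.* Write $X_{t\pm h}=X\pm hV+R_\pm$. If $n_h$ is the number of kicks in $[t-h,t+h]$, then $|R_\pm|\le h^2\Xi+hn_h$. So $\mathbb E|R_\pm|^2=O(h^3)$. Coupling $X_{t\pm h}$ with $Y_{\pm h}$ gives
$$u(t\pm h)\le\tfrac12\mathbb E|X\pm hV-Y_{\pm h}|^2+\mathbb ER_\pm\cdot(X-Y)+O(h^{5/2}).\tag{6}$$
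With $\omega(s)=(h-|s-t|)_+$, we have
$$R_++R_-=-\int\omega(s)X_s\,ds-\frac1\Lambda\sum_{\text{kicks }s}\omega(s)\lambda_sg_s.$$

Let $\Delta_s$ be the supremum in (W3) at the kick $s$. Since $Y\in K$, Lemma 5 gives the pathwise bound
$$-\lambda_sg_s\cdot(X_s-Y)\le-\tfrac34\psi(X_s)+\tfrac54\Delta_s.$$
The right side does not involve $Y$, so the Poisson compensation formula applies to it. Replacing $X_s$ by $X$ on the left costs $O(h^2\mathbb E[\Xi n_h])=O(h^3)$ in the weighted sum. Using (W3) and $\int\omega=h^2$, we obtain
$$h^{-2}\mathbb E(R_++R_-)\cdot(X-Y)\le-\mathbb EX\cdot(X-Y)-\tfrac12\mathbb E\psi(X)+\tfrac54\eta+O(h),\tag{7}$$
uniformly in $t$. Taking $Y_{\pm h}=Y$ in (6) now gives the uniform upper bound.

For the sharp bound, use the couplings of Lemma 7 and let $\theta\to0$. Since
$$\mathcal E(\rho)-\mathcal E(\nu)-\mathbb EX\cdot(X-Y)=\mathrm{KL}(\nu\|\gamma)-\mathrm{KL}(\rho\|\gamma)-u,$$
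inequalities (6) and (7) give
$$\limsup D_hu+u\le2H_v-\big[\mathrm{KL}(\rho\|\gamma)+\tfrac12\mathbb E\psi\big]-\log\gamma(K)+\tfrac54\eta.$$
Let $I=\int e^{-\psi/4}d\gamma\ge\int e^{-\psi}d\gamma$. Then
$$\mathrm{KL}(\rho\|\gamma)+\mathbb E\psi\ge H_x-\log I,\qquad\mathrm{KL}(\rho\|\gamma)+\tfrac14\mathbb E\psi\ge-\log I.$$
Averaging with weights $1/3$ and $2/3$ shows that the bracket is at least $H_x/3-\log I$. Apply (W1). ∎

### 2.4 Proof of Proposition 4

The function $u$ is continuous. Summation by parts gives
$$\int_h^{\pi-h}D_hu(t)\sin t\,dt\longrightarrow u(0)+u(\pi)-\int_0^\pi u(t)\sin t\,dt.$$
Apply the reverse Fatou lemma and Lemma 8, and use $u\ge0$ and $H_v=H-H_x$. The result is
$$\tfrac73\,\mathbb EH_x(\tau)\le2\,\mathbb EH(\tau)+\tfrac94\eta.$$
We may assume $\delta\le\eta/10$. Lemma 6 gives $H(t)\le H(0)+7\delta(1+H(0))$. By convexity of relative entropy,
$$\mathrm{KL}(\rho P\|\mu)\le\tfrac78\mathrm{KL}(\rho\|\mu)+2\eta,\qquad\mathrm{KL}(\mu P\|\mu)\le7\delta.\tag{8}$$

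It remains to remove the bias $\eta$. Start from $\gamma$. By (1) and (8), every iterate has relative entropy at most $L^2$. Choose $m=O(\ell)$ with $(7/8)^m\cdot2(L^2+2)/\varepsilon\le4\eta$. By Pinsker's inequality, $\mathrm{TV}(\mu P^m,\mu)\le2m\sqrt\delta\le\varepsilon/10$.

Let $\rho=r\mu$ be an iterate and put $b=\mathrm{TV}(\rho,\mu)$. Suppose $b\ge\varepsilon/2$. Write $\rho-\mu=b(\rho^+-\rho^-)$, where $\rho^\pm=(r-1)_\pm\mu/b$. Since $\int r\log_+r\,d\mu\le L^2+1$,
$$\mathrm{KL}(\rho^\pm\|\mu)\le(L^2+1)/b+\log(1/b)\le2(L^2+2)/\varepsilon.$$
By (8), each of $\rho^\pm P^m$ has relative entropy at most $20\eta$, so each is within $1/10$ of $\mu$. Thus $\mathrm{TV}(\rho P^m,\mu)\le b/5+\varepsilon/10\le b/2$. If instead $b<\varepsilon/2$, then $\mathrm{TV}(\rho P^m,\mu)\le\varepsilon$.

Hence $O(\ell^2)$ rounds bring the law within $\varepsilon$ of $\mu$. Each round costs $O(L\sqrt\ell)$ calls.

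By (W1), $\mu(K)\ge e^{-\eta-\delta}$ and $\mathrm{TV}(\mu|_K,\nu)\le\delta$. Run $O(\ell)$ independent copies and return the first output in $K$, or an arbitrary point if there is none. The error is $O(\varepsilon)$, and rescaling $\varepsilon$ finishes the proof. The cost bound holds whether or not (W1) does. ∎

We will check (W1) as follows. Suppose $K=\{\phi\le0\}$ and $\gamma(\phi\le t)\le e^{pt}\gamma(K)$ for all $t\ge0$. Then, for $\beta=10^4p$,
$$\int e^{-\beta\phi_+/4}d\gamma=\int_0^\infty\tfrac\beta4e^{-\beta t/4}\gamma(\phi\le t)\,dt\le\frac{\gamma(K)}{1-4p/\beta}\le e^\eta\gamma(K).\tag{9}$$

## 3. Proof of Theorem 1

Rescale so that $\alpha=1$. By (1) and (F1),
$$W_2(\mu_f,\gamma)\le G.\tag{10}$$

### 3.1 Upper bound

Put $\ell=\log(2\bar G/\varepsilon)$ and replace $G$ by the larger Lipschitz bound $\bar G\sqrt\ell$. Draw $X_*\sim\gamma$ and set $F=(f-f(X_*))/G$. With probability at least $1-\varepsilon/4$ we have $|\mathbb E_\gamma F|\le CG$. Condition on such an $X_*$.

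Consider the density proportional to $e^{-|x|^2/2-Gz}$ on $K=\{(x,z):F(x)\le z\}$. Under it, $x\sim\mu_f$ and $z=F(x)+\xi/G$, with $\xi$ an independent standard exponential variable. Let $\sigma$ be the law of $z$. By (10) and (F1), $|\mathbb E_{\mu_f}F|\le CG$ and $\mathbb Ez^2\le CG^2$.

Starting from $y_0=0$, run the Gibbs chain
$$(x_j,z_j)\sim N((0,y_j-G),I)|_K,\qquad y_{j+1}\sim N(z_j,1).$$
Its $z$-kernel preserves $\sigma$. Let $r_j$ be the density of $z_j$ relative to $\sigma$. Since $r_0\propto e^{-z^2/2}$, Jensen's inequality gives $r_0\le M:=e^{CG^2}$. Hence $r_j\le M$ for all $j$.

**The chain converges in $O(\ell)$ steps.** Every smooth density $0<r\le M$ satisfies
$$\operatorname{Ent}_\sigma r\le C\int r'^2/r\,d\sigma.\tag{11}$$
To see this, put $\bar r(\xi)=\mathbb E_xr(F(x)+\xi/G)$, so that $\operatorname{Ent}_\sigma r=\mathbb E_\xi\operatorname{Ent}_xr+\operatorname{Ent}\bar r$. The first term is bounded by (F1). For the second, use the elementary inequality
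$$t\log t-t+1\le(2+\log M)(\sqrt t-1)^2\qquad(0\le t\le M).$$
The exponential law has Poincaré constant $4$, so
$$\operatorname{Ent}\bar r\le2(2+\log M)\operatorname{Var}\sqrt{\bar r}\le\frac{2(2+\log M)}{G^2}\int r'^2/r\,d\sigma.$$
This proves (11).

Let $q$ be the density of $y_{j+1}$ relative to $\sigma*N(0,1)$. Then $r_{j+1}(z)=\mathbb Eq(z+N)$ with $N$ standard normal. A measure whose mean differs from that of $N(z,1)$ by $b$ has relative entropy at least $b^2/2$. Data processing and the chain rule therefore give
$$\operatorname{Ent}_\sigma r_j\ge\operatorname{Ent}q\ge\operatorname{Ent}_\sigma r_{j+1}+\tfrac12\int\frac{r_{j+1}'^2}{r_{j+1}}d\sigma\ge(1+c)\operatorname{Ent}_\sigma r_{j+1}.$$
The conditional law of $x_j$ given $z_j$ is already correct. So $x_k$ is within $\varepsilon/4$ of $\mu_f$ for some $k=O(\ell)$.

**Each step costs $O(G\ell^{7/2})$ queries.** We have $r_j\le e^{CG^2}$, $z\ge F(x)$ and $G^2\ge\ell$. By Gaussian concentration under $\mu_f$, all centres $m=y_j-G$ with $j\le k$ are at least $-C_1G$, except with probability $\varepsilon/4$.

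Let $\gamma_m=N((0,m),I)$ and $\Psi(m)=\log\gamma_m(K)\le0$. This function is concave by (F2). For $m\ge-C_1G$, the event $\{F(x)\le CG\le z\}$ shows that $\Psi(m-G)\ge-C'G^2$. Hence $\Psi'(m)\le C'G=:p$, and
$$\gamma_m(F(x)-z\le t)=e^{\Psi(m+t)}\le e^{pt}\gamma_m(K).$$
By (9), $\psi=10^4p\,(F(x)-z)_+$ satisfies (W1) for $\gamma_m$. It is convex and $O(G)$-Lipschitz. One query gives an exact subgradient of $\psi$, which satisfies (W2) and (W3).

Apply Proposition 4 with error $\varepsilon/(4k)$ at each step, and couple with the exact chain. The total error is at most $\varepsilon$. The cost is $O(kG\ell^{7/2})=O(\bar G\ell^5)$. ∎

### 3.2 Lower bound

We use a random version of Nemirovski's function. Put $k=\lfloor cG/\sqrt{\log G}\rfloor$ and $b=4\sqrt{\log k}$. Let $a_1,\dots,a_k$ be independent and uniform on $\{\pm d^{-1/2}\}^d$, and let $f(x)=G\max_ia_i\cdot x$. The oracle returns $f(x)$ and $Ga_i$ for the least maximizing index $i$. Define
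$$\mathcal A=\{x:|x|\le2\sqrt d,\ \max_ia_i\cdot x\le-b\}.$$

As $d\to\infty$, the Gram matrix of the $a_i$ tends to the identity in probability. So, with probability tending to one, $\gamma(\max_ia_i\cdot x\le-2b)\ge e^{-Ckb^2}$. In that case, for small $c$,
$$\mu_f(\max_ia_i\cdot x>-b)\le e^{-Gb+Ckb^2}\le1/20.$$
By (10), $\mu_f(|x|>2\sqrt d)\to0$. For large $d$, a sampler with error $1/4$ therefore outputs a point of $\mathcal A$ with probability at least $0.65$.

Fix the algorithm's random seed, and consider runs with at most $k/2$ queries. For each sequence $I\in[k]^{\lfloor k/2\rfloor}$, let $x_I$ be the output when the $j$th query $x$ is answered by $(Ga_{I_j}\cdot x,\ Ga_{I_j})$. Put $x_I=0$ if there is no output within this budget. The true output of such a run is one of the $x_I$.

Each $x_I$ is independent of the vectors $a_i$ whose indices do not occur in $I$. There are at least $k/2$ of these. If $|x_I|\le2\sqrt d$, Hoeffding's inequality gives $\Pr(a_i\cdot x_I\le-b)\le e^{-b^2/8}=k^{-2}$ for each of them. Therefore
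$$\Pr(\text{some }x_I\in\mathcal A)\le k^{k/2}k^{-k}.$$
So the sampler makes more than $k/2$ queries with probability at least $1/2$. ∎

## 4. Membership oracles

Let $K$ be a convex body with $B(0,1)\subset K\subset B(0,D)\subset\mathbb R^n$. Let $\mu\propto e^{-v\cdot x}1_K$, where $v$ is known and $v\cdot x\ge-21n$ on $K$. For $s\ge1$ define
$$\mu_y\propto e^{-|x-y|^2/(2s)}\mu,\qquad\text{that is,}\quad\mu_y=N(y-sv,sI)|_K.$$

**Proposition 9.** The measure $\mu_y$ can be sampled with error $\varepsilon$ using $\widetilde O(np\sqrt s)$ membership queries, where $p=22n+|y|^2/(4s)$.

Theorem 2 is the case $v=y=0$.

*Proof.* Let $\mathcal N=N(y-sv,sI)$. For $x\in K$ and $t\ge0$, its log-density at $(1+t)x$ exceeds that at $x$ by at most
$$-t\,v\cdot x+t(x\cdot y-|x|^2)/s\le t\big(21n+|y|^2/(4s)\big).$$
Including the Jacobian gives $\mathcal N((1+t)K)\le e^{pt}\mathcal N(K)$.

Let $\|\cdot\|_K$ be the gauge of $K$. Put $\beta=10^4p$ and $\psi_0=\beta(\|x\|_K-1)_+$, which is convex and $\beta$-Lipschitz. We apply Proposition 4 in the coordinates that make $\mathcal N$ standard. Gradients are multiplied by $\sqrt s$ there, so $L=\beta\sqrt s$.

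Let $\xi$ be uniform on $[-\theta,\theta]^n$, where $\beta\theta\sqrt n=\delta$, and put $\psi(x)=\mathbb E\psi_0(x+\xi)$. Then $\psi_0\le\psi\le\psi_0+\delta$, so (9) gives (W1).

To compute $g(x)$, draw $\xi$ and take forward differences of $\psi_0$ at $x+\xi$ with step $h$. Evaluate $\psi_0$ to accuracy $h^2$ by bisection, and project the resulting vector onto $B(0,\beta)$.

By convexity, the exact $i$th difference quotient lies between $\partial_i\psi_0(x+\xi)$ and $\partial_i\psi_0(x+\xi+he_i)$. The expectations of these two bounds differ by at most $\beta h/\theta$. For inverse-polynomially small $h$, the error $\Delta=|g-\nabla\psi_0(x+\xi)|$ thus satisfies
$$\mathbb E\Delta\le n(\beta h/\theta+2h)\le\delta/(D\sqrt s).$$
This gives (W2). For $x'\in K$, convexity gives
$$\nabla\psi_0(x+\xi)\cdot(x-x')\ge\psi_0(x+\xi)-\beta|\xi|\ge\psi(x)-3\delta.$$
Also $|x-x'|\le D(2+\psi(x))$. The left side of (W3) is therefore at most $5\delta+\delta\psi(x)$, so (W3) holds.

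One oracle call costs $\widetilde O(n\log(2+|x|))$ membership queries. In standard coordinates, the norm of the position is at most the sum of the norms of all Gaussian draws plus the number of kicks. This sum has polynomially bounded second moment, so bisection adds only a polylogarithmic factor in expectation. ∎

## 5. Proof of Theorem 3

### 5.1 Reduction to Section 4

Consider the density proportional to $e^{-nt}$ on
$$\{(x,t):V(x)-V(0)\le n(t+11)\}.$$
This set contains the unit ball, satisfies $t\ge-21$, and admits a membership test using one evaluation of $V$. The $x$-marginal is the target.

Convexity gives $\mathbb Ee^{(V(X)-\inf V)/2}\le2^n$. Also, $n(t+11)-V(X)+V(0)$ is standard exponential. Hence $\mathbb Et^2\le C$.

Intersect the set with a ball of radius $CR/\sqrt\varepsilon$. This removes mass at most $\varepsilon/4$. After changing $\kappa$ and $R$ by constant factors and renaming the dimension, we may assume that the target $\mu$ is as in Section 4.

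We run the proximal sampler from the origin:
$$x_{-1}=0,\qquad y_j\sim N(x_{j-1},sI),\qquad x_j\sim\mu_{y_j}.\tag{12}$$
For isotropic $\mu$, we will show that the first step already gives a warm start at $s=\widetilde O(n^{1/4})$.

### 5.2 A warm start in one step

**Lemma 10.** Suppose $X\sim\rho$, and $Y$ given $X=x$ has density proportional to $e^{-|y-x|^2/(2s)-U(y)}$, with $U$ convex. Then the operator $\mathcal Th=\mathbb E[\mathbb E[h(X)|Y]|X]$ has norm at most $C_P(\rho)/s$ on mean-zero functions in $L^2(\rho)$.

*Proof.* For bounded $q$, let $Bq(x)=\mathbb E[q(Y)|X=x]$. Then $\nabla Bq=\mathrm{Cov}(q,Y|x)/s$. By (F1), $\mathrm{Cov}(Y|x)\preceq sI$, so $|\nabla Bq|^2\le\operatorname{Var}(q|x)/s$. The Poincaré inequality gives $\operatorname{Var}(Bq)\le(C_P(\rho)/s)\operatorname{Var}q$. This extends to $L^2$ by density, and $\mathcal T=BB^*$. ∎

**Lemma 11.** Let $\rho_s$ be the law of $x_0$ in (12), and let $Q=d\rho_s/d\mu$. If $s\ge s_0:=C_0\kappa^{3/4}R^{1/2}\log n$, with $C_0$ a large constant, then $\int Q^2d\mu\le5$.

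*Proof.* Put $U(y)=\log\int e^{x\cdot y/s-|x|^2/(2s)}d\mu(x)$. This function is convex and Lipschitz. The pair $(X,Y)=(x_0,y_0)$ has density
$$\mu(x)\,(2\pi s)^{-n/2}e^{-|y-x|^2/(2s)-U(y)}.$$
Hence $Q(x)=\mathbb Ee^{-U(x+\sqrt sN)}$ with $N\sim\gamma$, and $Q$ is log-concave by (F2). Since $\nabla U(y)=\mathbb E[X|Y=y]/s$, we have
$$\nabla\log Q=-\mathcal T(\mathrm{id})/s.$$
Applying Lemma 10 to each coordinate gives
$$\int|\nabla\log Q|^2d\rho_s\le\frac{|\mathbb E_{\rho_s}X|^2}{s^2}+\frac{C_P(\rho_s)^2\,\mathbb E_{\rho_s}|X|^2}{s^4}.\tag{13}$$

Suppose that $s\ge s_0$ and $\mathrm{TV}(\rho_s,\mu)\le1/10$. The measure $\rho_s$ is log-concave. By Markov's inequality and (F5), the second moment of any seminorm under $\rho_s$ is at most $C$ times its second moment under $\mu$. With (F4), this gives
$$|\mathbb E_{\rho_s}X|^2\le C\kappa,\qquad\mathbb E_{\rho_s}|X|^2\le CR^2,\qquad C_P(\rho_s)\le C\kappa\log n.$$
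Now (13) and the Poincaré inequality for $\mu$ yield
$$\mathrm{TV}(\rho_s,\mu)^2\le\operatorname{Var}_\mu\sqrt Q\le C\Big(\frac{\kappa^2\log n}{s^2}+\frac{\kappa^3R^2\log^3n}{s^4}\Big)\le10^{-4}.$$

So for $s\ge s_0$ the distance $\mathrm{TV}(\rho_s,\mu)$ never lies in $(1/100,1/10]$. Since $\mu$ has compact support, dominated convergence shows that this distance is continuous in $s$ and tends to $0$ as $s\to\infty$. It is therefore at most $1/100$ for every $s\ge s_0$.

It follows that $\mu(Q\ge1/2)\ge0.98$ and $\mu(Q\ge2)\le0.01$. The function $t\mapsto\mu(\log Q\ge t)$ is log-concave by (F2). Since $98>4^3$, we get $\mu(Q\ge q)\le0.01(q/2)^{-3}$ for $q\ge2$. Integrating gives $\int Q^2d\mu\le5$. ∎

### 5.3 Conclusion

Take $s=s_0$ and $\ell=\log(n/\varepsilon)$. By (F4) and Lemma 10 with $U=0$, each later step of (12) divides the $\chi^2$-divergence from $\mu$ by at least $4$. So $O(\ell)$ steps give error $\varepsilon/4$.

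All iterates have bounded $\chi^2$-divergence. By Cauchy–Schwarz and (F5), they all satisfy $|x_j|\le CR\ell$, except with probability $\varepsilon/8$. Since $R^2\le Cns$, we then have $|y_j|^2/s\le Cn\ell^2$ at all steps, except with total probability $\varepsilon/4$. Stop the algorithm if this bound fails.

Implement each step by Proposition 9 with error $c\varepsilon/\ell$. The total cost is $\widetilde O(n^2\sqrt{s_0})=\widetilde O(n^2R^{1/4}\kappa^{3/8})$. ∎

## 6. Symmetric bodies: a conditional quadratic bound

Call $X$ *$\sigma$-subgaussian* if $\mathbb Ee^{\theta\cdot X}\le e^{\sigma^2|\theta|^2/2}$ for all $\theta$.

**Hypothesis (B).** Every $\sigma$-subgaussian log-concave measure on $\mathbb R^n$, $n\ge2$, has log-Sobolev constant at most $C\sigma^2\log^Cn$.

Bizeul [18] conjectured this without the logarithm. A proof has been announced by OpenAI, as reported in [19]. We have not verified that proof and treat (B) as an assumption.

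**Theorem 12.** Assume (B). Let $K=-K\supset B(0,1)$ be a convex body whose uniform measure $\mu$ has covariance at most $\kappa I$. Then $\mu$ can be sampled from a cold start with $\widetilde O(n^2\sqrt\kappa)$ membership queries.

*Proof.* To analyse (12), rescale so that $\kappa=1$. Then $K$ has diameter $O(n)$. Put $\ell=\log(n/\varepsilon)$, $\delta=c\varepsilon^2/n^2$ and $k=\lceil C\ell\rceil$.

*Most of $\mu$ is subgaussian.* In stochastic localization of an isotropic log-concave measure, the covariance stays below $2I$ until time $t\le c/\log^2n$ with probability at least $1-e^{-c/t}$ [20]. Take $t=c/\ell^2$, and stop if this bound fails. The stopped mean is $\sqrt{2t}$-subgaussian, and the localized measure at time $t$ is $t$-strongly log-concave. Draw from that measure if no stop occurred, and use the stopped mean otherwise.

Our $\mu$ is a linear contraction of an isotropic measure. So $X^*\sim\mu$ agrees with a $\sigma$-subgaussian vector with probability $1-\delta$, where $\sigma=C\ell$.

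*A convex core.* Put $r_0=C\sigma\sqrt\ell$ and start with $\mathcal G=K$. Whenever a unit vector $\theta$ and some $r\ge r_0$ satisfy
$$\mu(\mathcal G\cap\{|\theta\cdot x|>r\})>e^{-r^2/(16\sigma^2)},$$
remove this piece from $\mathcal G$. The process terminates because $K$ is bounded. The removed pieces are disjoint, so $\sum_ie^{-r_i^2/(16\sigma^2)}\le1$.

Any $2\sigma$-subgaussian vector therefore violates one of the added constraints with probability at most $2\sum_ie^{-r_i^2/(8\sigma^2)}\le\delta$. In particular $\mu(\mathcal G)\ge1-2\delta$. The measure $\mu|_{\mathcal G}$ is symmetric, log-concave and $O(r_0)$-subgaussian. By (B) and the Otto–Villani theorem, it satisfies $W_2^2\le A\,\mathrm{KL}$ with $A=\ell^{O(1)}$.

*Contraction.* Each half-step of (12) is $(1/s)$-strongly log-concave. Each also maps $1$-Lipschitz functions to $1$-Lipschitz functions; for the second half-step, use $\nabla_y\mathbb E_{\mu_y}h=\mathrm{Cov}_{\mu_y}(h,X)/s$ and (F1). By (F1) and symmetry, $x_j$ is thus $\sqrt{2(k+1)s}$-subgaussian for $j\le k$.

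Let $s\ge\sigma^2$ and $\lambda=\sigma/\sqrt{2(k+1)s}$. Let $\rho_j$ be the law of $x_j$, and put $H_j=\mathrm{KL}(\rho_j\|\mu)$. Couple $x_j$ optimally with $X^*$, and let $\rho'$ be the law of $(1-\lambda)X^*+\lambda x_j$.

This vector lies in $K$ and agrees with a $2\sigma$-subgaussian vector with probability $1-\delta$. So $\rho'(\mathcal G)\ge1-2\delta$. Displacement convexity [16] gives $\mathrm{KL}(\rho'\|\mu)\le\lambda H_j$. Conditioning both measures on $\mathcal G$ yields
$$\lambda W_2(\rho_j,\mu)=W_2(\rho',\mu)\le\sqrt{2A\lambda H_j}+Cn\sqrt\delta.$$
By convexity of relative entropy and data processing,
$$H_{j+1}\le\frac{W_2^2(\rho_j,\mu)}{2s}\le\frac{2A}{\lambda s}H_j+Cn^2\delta,\qquad H_0\le n.$$
Some $s=\ell^{O(1)}$ makes the coefficient at most $1/2$. Then $H_k\le\varepsilon^2/8$.

Subgaussianity also gives $|y_j|^2/s=\widetilde O(n)$ for all $j\le k$, except with probability $\varepsilon/4$. Undo the scaling and apply Proposition 9 as in Section 5.3. ∎
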